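# Empirical Risk Minimization and Linear Programming in Least-Squares Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We minimize a linear function over a product of constant-dimensional convex sets, with $n$ variables and $d$ equality constraints, in time $\widetilde O((nd+d^{\omega+o(1)})\log(1/\delta))$. This holds for all $n\ge d$ and every value of the matrix multiplication exponent $\omega$, and it matches the best known bound for dense least squares. It improves the theorem of Lee, Song and Zhang and its successors, and it is new even for linear programs. The algorithm does not use inverse maintenance.

## 1. Introduction

We study the general form of empirical risk minimization of Lee, Song and Zhang [LSZ]:
$$\mathrm{OPT}=\min\{c^\top x:\ Ax=b,\ x\in K=K_1\times\dots\times K_m\}.\tag{P}$$
We keep the setting of their main theorem [LSZ, Theorem C.3]:

- (P) is feasible, and $A\in\mathbb R^{d\times n}$ has rank $d$.
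- Each $K_i\subset\mathbb R^{n_i}$ is compact and convex, with $n_i=O(1)$.
- Each $K_i$ has a self-concordant barrier $\phi_i$ with parameter $\nu=O(1)$, whose gradient and Hessian can be evaluated in time $O(1)$.
- The minimizer $x^\circ$ of $\sum_i\phi_i$ is given, $\|x\|_2\le R$ on $K$, and $\|c\|_2\le L$.

Time means the number of operations on real numbers. Exponentials, square roots and eigendecompositions of constant-size symmetric matrices have unit cost.

### Previous results

The table omits logarithmic and $n^{o(1)}$ factors. Here $\alpha$ is the dual exponent of matrix multiplication, and LP is the case where the $K_i$ are intervals.

| Problem | Source | Time |
|---|---|---|
| (P) | Lee–Song–Zhang [LSZ]; deterministically, Jiang–Li–Sidford–Zhang [JLSZ] | $n^\omega+n^{2.5-\alpha/2}+n^{2+1/6}$ |
| (P) | Liu–Peng–Tang–Weng–Yang [LPT+] | $nd+d^6\sqrt n$ |
| dual of (P) | cutting planes [JLSW] | $nd^2$ |
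| LP | Jiang–Song–Weinstein–Zhang [JSWZ], after [CLS, B] | $n^\omega+n^{2.5-\alpha/2}+n^{2+1/18}$ |
| LP | van den Brand et al. [BLL+], after [BLSS] | $nd+d^{2.5}$ |
| **(P) and LP** | **this paper** | $nd+d^\omega$ |

### The new result

Let $\mathrm{MM}(d)=d^{\omega+o(1)}$ be the time to multiply two $d\times d$ matrices.

**Theorem 1.** For $0<\delta\le1/2$, a randomized algorithm finds, with probability at least $1-n^{-10}$, a point $x\in K$ such that
$$c^\top x\le \mathrm{OPT}+LR\delta,\qquad \|Ax-b\|_1\le 3\delta\Big(R\sum_{i,j}|A_{ij}|+\|b\|_1\Big).$$
Its running time is
$$\big(nd+\mathrm{MM}(d)\big)\,\log(1/\delta)\,\log^{O(1)}\!\big(2+n\log(1/\delta)\big).$$

The accuracy guarantee is that of [LSZ]. The running time is better in two ways.

1. **It is polynomially faster with today's matrix multiplication.** With $\omega\le9/4$ [O], the bound is $nd+d^{9/4+o(1)}$. For $n=d^a$ this improves the best bound in the table for all $1<a<10$ in the case of (P), and for all $1<a<3/2$ in the case of LP. Dense instances of (P) take almost linear time once $n\ge d^{5/4}$, compared with $n\ge d^{10}$ in [LPT+].
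2. **It has no extra terms.** The bound is at most $n^{\omega+o(1)}$ whatever $\omega$ is. This settles the question, pursued in [CLS, JSWZ], of removing the terms $n^{2+1/6}$ and $n^{2+1/18}$. The dependence on $\alpha$ also disappears.

For $n=\Theta(d)$ and today's bound on $\omega$, the exponent is unchanged. We do not optimize logarithmic factors or analyze bit complexity.

### The idea

The following sketch is motivation only. Take $n\approx d$, rescale at a well-centered point, and let $\Pi$ project onto the row space of the constraints. The barrier defines pairs $(\xi,\sigma)$ of primal and dual displacements, parametrized by $z=\xi-\sigma$ and satisfying $\xi^\top\sigma\le O(n)$. Put $r=\Pi\xi-(I-\Pi)\sigma$. Then $\xi-r$ and $\sigma+r$ satisfy the primal and dual linear constraints, and
$$z^\top r=\|r\|_2^2-\xi^\top\sigma .$$
Set $z=\sinh\theta$ and update $\theta\leftarrow\theta-\eta(h^\top r)h$, where $h$ is a random sign vector. The expected change of $\Phi=\sum_j\cosh\theta_j$ is about
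$$-\eta\|r\|_2^2+O(\eta n)+\eta^2\Phi\|r\|_2^2 .$$
For $\eta=1/\widetilde O(n)$ the first term pays for the noise. So $\|\theta\|_\infty$ stays logarithmic, and after $\widetilde O(n)$ steps the average of $r$ is small in every coordinate. This is enough for a long step. Each update costs $O(n)$, since all the vectors $\Pi h$ can be precomputed by one matrix product.

Several ingredients come from earlier work.

- Stochastic exponential weights for matrix games go back to [GK]. Our starting point was the coordinate method of [CJST], whose bounds depend on Euclidean row and column norms.
- The residual $r$ is that of Douglas–Rachford splitting, in the form of [Sp].
- Precomputing fresh sketches by fast matrix multiplication is from [LSZ].
- For $n\gg d$ we use Lewis weights [LS, CP] and detection of large changes on dyadic time intervals [BLSS, LV].

Section 3 gives the inner solver, Section 4 the weights, and Section 5 the outer loop.

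## 2. Preliminaries

Assume $n,\nu\ge2$. Constants in $O(\cdot)$, $\lesssim$ and $\asymp$ depend only on $\nu$ and $\max_i n_i$. For matrices, $\lesssim$ and $\asymp$ refer to the Loewner order. Put
$$\ell=\lceil C_0\ln(2+n\ln(1/\delta))\rceil,\qquad \epsilon=\ell^{-5},\qquad T=\ell^7,\qquad \Gamma=dT .$$
The constant $C_0$ is chosen last. Thus $\ell$ exceeds every other constant, and every quantity $(n\ell)^{O(1)}$ below is at most $\exp(\ell/10)$.

The notation $\widetilde O$ hides powers of $\ell$. "Whp" means with failure probability at most $(n\ell)^{O(1)}\exp(-\ell)$. We write $\operatorname{avg}_k$ for a uniform average.

### Sketches

We use three standard facts.

**(S1)** Given $Z\in\mathbb R^{n\times d}$, in time $\widetilde O(nd)$ one can compute $Z'$ with $\widetilde O(d)$ rows such that whp $Z'^\top Z'\asymp Z^\top Z$ [T].

**(S2)** (Johnson–Lindenstrauss.) A normalized random sign matrix with $O(\ell)$ rows whp preserves, within a factor 2, all norms in a fixed subspace of constant dimension.

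**(S3)** (Heavy hitters [KNPW]; see [LPT+, §2.3].) For $1\le\mu\le n$ one can construct in time $\widetilde O(n)$ a random matrix $\Pi_\mu$ with $\widetilde O(\mu)$ rows and $\widetilde O(1)$ nonzeros per column, with the following property. For any fixed $x\in\mathbb R^n$, from $\Pi_\mu x$ and a bound $X\ge\|x\|_2$, $X>0$, one computes in time $\widetilde O(\mu)$ a list that whp contains every $j$ with $x_j^2\ge X^2/\mu$. The failure probability needed here follows by repetition.

### Barriers

In this subsection, $\phi$ is a $\nu$-self-concordant barrier for a convex body $K$, and $\|h\|_x^2=h^\top\nabla^2\phi(x)h$. For $x,x'\in\operatorname{int}K$ and $y\in K$, we use the following from [N, Ch. 4]:

- (Dikin ellipsoid.) If $\|h\|_x\le1$, then $x+h\in K$.
- $\nabla\phi(x)^\top(y-x)\le\nu$.
- $(\nabla\phi(x')-\nabla\phi(x))^\top(x'-x)\ge \|x'-x\|_x^2/(1+\|x'-x\|_x)$.
- On a self-concordant $f$, the damped Newton method started at $x$ reaches Newton decrement $\epsilon'\le1/10$ in $O(f(x)-\min f+\log\log(1/\epsilon'))$ steps. Such a point is within $O(\epsilon')$ of the minimizer in value and in local norm.

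**Lemma 2.** Let $x,x^1,x^2,\ldots\in\operatorname{int}K$ and $y,x^*\in K$.

(a) $\|y-x\|_x\le4\nu+\nabla\phi(x)^\top(x-y)$. In particular, $x\pm h\in K$ implies $\|h\|_x\le4\nu$.

(b) $\|h\|_{(x+y)/2}\le8\nu\|h\|_x$ for all $h$.

(c) If $x^+=\gamma\operatorname{avg}_kx^k+(1-\gamma)y$ with $0<\gamma\le1$, then
$$\|x^+-x^*\|_{x^+}\le\frac{4\nu}{\gamma}\operatorname{avg}_k\big(1+\|x^k-x^*\|_{x^k}\big).$$

*Proof.* (a) For $x'=(x+y)/2$,
$$\nu\ge\nabla\phi(x')^\top(x'-x)\ge\tfrac12\nabla\phi(x)^\top(y-x)+\tfrac12\|y-x\|_x-1.$$

(b) If $\|h\|_x=1$, then $(x+y)/2\pm h/2\in K$. Apply (a).

(c) Let $\pi(x)$ be the gauge of $K-x^*$ at $x-x^*$. It is convex, at most 1 on $K$, and less than 1 on the interior. Hence $\psi=1/(1-\pi)$ is convex on the interior, and $\psi(x^+)\le\gamma^{-1}\operatorname{avg}_k\psi(x^k)$.

It remains to show $r/(4\nu)\le\psi(x)\le1+r$, where $r=\|x-x^*\|_x$. We may assume $r>0$. The upper bound follows from $x+(x-x^*)/r\in K$. Since $1/\pi\ge2-\pi$, both points $x\pm(1-\pi(x))(x-x^*)$ lie in $K$, so (a) gives the lower bound. ∎

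**Lemma 3.** Let $P\ge2$ and suppose $\nabla^2\phi(0)=I$. Given $P^{-1}I\preceq D\preceq I$ and $\|z\|_2\le P$, in $O(\log P)$ Newton steps one finds $\xi\in\operatorname{int}K$ with
$$\|\xi+D^{-1}\nabla\phi(\xi)-z\|_2\le1.$$

*Proof.* Let $q(\xi)=\frac12(\xi-z)^\top D(\xi-z)$, and let $\xi_\mu$ minimize $f_\mu=\phi+\mu q$.

The unit ball lies in $K$. Integrate $\nabla\phi(x)^\top(y-x)\le\nu$ along $[0,\xi]$, with $y=-\xi/\|\xi\|_2$, to get $\phi(0)-\phi(\xi)\le\nu\ln(1+\|\xi\|_2)$. Thus $f_\mu(0)-\min f_\mu=O(\log P)$ for a power of two $\mu\asymp P^{-2}$.

Start with this $\mu$ and double it until it reaches 1, each time reducing the decrement to $1/10$. We have
$$f_{2\mu}(\xi_\mu)-f_{2\mu}(\xi_{2\mu})\le\mu\big(q(\xi_\mu)-q(\xi_{2\mu})\big)\le\nabla\phi(\xi_\mu)^\top(\xi_{2\mu}-\xi_\mu)\le\nu .$$
Replacing $\xi_\mu$ by the computed point changes $f_{2\mu}=2f_\mu-\phi$ by $O(1)$. So each doubling costs $O(1)$ steps.

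Strong convexity of $f_1$ gives $\|\xi_1\|_2\le P^{O(1)}$, and therefore $\|\nabla\phi(\xi_1)\|_2\le P^{O(1)}$. Lemma 2(a), applied to all $y$ in the unit ball, then gives $\nabla^2\phi(\xi_1)\preceq P^{O(1)}I$. Reducing the decrement for $f_1$ to a sufficiently small inverse power of $P$ gives $\|\nabla f_1(\xi)\|_2\le1/P$, which suffices. ∎

## 3. The inner solver

The input consists of a rank-$d$ matrix $U\in\mathbb R^{n\times d}$ with rows $u_j^\top$, weights $W=\operatorname{diag}(w)$, and a vector $\beta\in\mathbb R^d$. Put $B=U^\top W$ and $H=U^\top WU$. The matrix $H$ is never computed. We assume
$$w_j\ge d/n,\qquad \sum_jw_j\lesssim d,\qquad u_j^\top H^{-1}u_j\lesssim1.\tag{1}$$
From now on,
$$\langle a,a'\rangle=\sum_jw_ja_ja'_j,\qquad \|a\|^2=\langle a,a\rangle,\qquad \|a\|_{w,1}=\sum_jw_j|a_j|.$$
The norms $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_\infty$ are unweighted.

The coordinates are partitioned into blocks of size $O(1)$. Block $i$ has a deterministic oracle that maps $z_i$ to a pair $(\xi_i,\sigma_i)$ with $\|\xi_i-\sigma_i-z_i\|_\infty\le1$. It takes time $\widetilde O(1)$ when $\|z_i\|_\infty\le\exp(\ell)$. A *response* is a pair $(\xi,\sigma)$ made of one oracle answer per block.

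A *reference pair* is a pair $(\xi^*,\sigma^*)$ such that

- $B\xi^*=\beta$ and $\sigma^*\in\operatorname{im}U$;
- $\|\xi^*\|_{w,1}+\|\sigma^*\|_{w,1}\lesssim\Gamma$;
- $\langle\xi-\xi^*,\sigma-\sigma^*\rangle\le O(d)$ for every response $(\xi,\sigma)$.

**Proposition 4.** Fix a reference pair, unknown to the algorithm. Whp, in time $\widetilde O(nd+\mathrm{MM}(d))$, one computes the average $(\bar\xi,\bar\sigma)$ of a sequence of responses $(\xi^k,\sigma^k)$ such that

(a) $\operatorname{avg}_k\langle\xi^k-\xi^*,\sigma^k-\sigma^*\rangle\ge-\epsilon\Gamma$;

(b) $B\bar\xi-\beta\in\epsilon B[-1,1]^n$ and $\bar\sigma\in\operatorname{im}U+\epsilon[-1,1]^n$;

(c) $\|\bar\xi-\bar\sigma\|_{w,1}\lesssim\ell\Gamma$.

The proof occupies Sections 3.1–3.5.

### 3.1 Auxiliary coordinates

Draw $s=\lceil C_1\ell\sum_jw_j\rceil$ independent indices $j_1,\dots,j_s$ with probabilities proportional to $w$. Let $U_S$ consist of the corresponding rows of $U$. Add $s$ new coordinates, each of weight $w_S=\sum_{j\le n}w_j/s\asymp1/\ell$, and extend the weighted norms to them. Put $H_S=w_SU_S^\top U_S$.

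For a large enough constant $C_1$, whp
$$\tfrac12H\preceq H_S\preceq2H,\qquad \|U_Sy\|_{w,1}\lesssim\|Uy\|_{w,1}\quad\text{for all }y\in\mathbb R^d.\tag{2}$$
The first statement follows from (1) and the matrix Chernoff bound [T].

For the second we argue as in [CP]. Let $Z=\sup\sum_r|u_{j_r}^\top y|$, taken over $\|Uy\|_{w,1}\le1$. For each fixed $y$ the sum has mean at most $1/w_S$. Symmetrization and contraction [LT, Lemma 6.3 and Theorem 4.12], with random signs $\varepsilon_r$, give
$$\mathbb E\exp(Z-1/w_S)\le\mathbb E\exp\Big(4\sup_y\Big|\sum_r\varepsilon_ru_{j_r}^\top y\Big|\Big)\le\mathbb E\exp\Big(4\max_j\Big|\sum_r\varepsilon_ru_{j_r}^\top H^{-1}u_j\Big|\Big).$$
The last step uses $y=\sum_jw_j(u_j^\top y)H^{-1}u_j$. For fixed $j$, the summands are independent, symmetric and bounded by $O(1)$. Their variances add up to $O(1/w_S)$. So the right side is at most $2n\exp(O(1/w_S))$, and Markov's inequality gives $w_SZ\lesssim1$ whp. This proves (2).

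### 3.2 A residual and its estimator

Define $Y=w_SH_S^{-1}U_S^\top$ and $M=UY$. The adjoint of $M$ for the weighted inner products is $M^*=U_SH_S^{-1}B$. We have $MU_S=U$. Since $U_SY$ is an orthogonal projection, (2) gives $\|M\|\le\sqrt2$.

For a response $(\xi,\sigma)$ and $\lambda\in\mathbb R^s$, put
$$e=\sigma-M\lambda,\qquad f=U_SH_S^{-1}(B\xi-\beta),\qquad g=Mf-e,$$
$$F=(g,\ M^*g-f),\qquad \hat v=(\xi-\sigma,\ \lambda).$$
Note that $\|F\|\asymp\|(g,f)\|\asymp\|(e,f)\|$.

Write $\sigma^*=Uy^*$, and set $\lambda^*=U_Sy^*$ and $v^*=(\xi^*-\sigma^*,\lambda^*)$. By (2), $\|v^*\|_{w,1}\lesssim\Gamma$.

Let $\xi',\sigma',\lambda'$ denote the differences from the starred vectors. Then $e=\sigma'-M\lambda'$ and $f=M^*\xi'$, so
$$\begin{aligned}\langle F,\hat v-v^*\rangle&=\langle g,\xi'-e\rangle-\langle\xi',M\lambda'\rangle\\&=\|e\|^2+\|f\|^2-\langle Mf,e\rangle-\langle\xi',\sigma'\rangle\\&\ge c_0\|F\|^2-\langle\xi-\xi^*,\sigma-\sigma^*\rangle\end{aligned}\tag{3}$$
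for an absolute constant $c_0>0$.

We have $F=(-e,0)+\mathcal T(g,f)$, where $\mathcal T$ is the linear map $\mathcal T(g,f)=(Mf,\,M^*g-f)$. We estimate the second term at random.

Take the first $n+s$ columns of a $\pm1$ Walsh–Hadamard matrix of order less than $2(n+s)$. Multiply column $j$ by $w_j^{-1/2}$ and by an independent random sign. For a uniformly random row $h$ and every $a\in\mathbb R^{n+s}$,
$$\mathbb E\,\langle h,a\rangle h=a,\qquad \mathbb E\,\langle h,a\rangle^2=\|a\|^2.\tag{4}$$

Write $h=(h',h'')\in\mathbb R^n\times\mathbb R^s$. For a fixed row, the coordinates of $Mh''$ and $M^*h'$ are Rademacher sums in the column signs. Their variances have the forms $u_j^\top H_S^{-1}u_j$ and $u_j^\top H_S^{-1}HH_S^{-1}u_j$, and both are $O(1)$. Also $\|h''\|_\infty=w_S^{-1/2}$. By Hoeffding's inequality, whp
$$\|\mathcal Th\|_\infty\lesssim\sqrt\ell\quad\text{for every row }h.\tag{5}$$
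We condition on (2) and (5).

### 3.3 The process

Set
$$\Lambda=\ell^2\Gamma,\qquad \rho=\ell^{-4},\qquad \underline w=\min(d/n,w_S).$$
Let $J$ be the least power of two for which $\eta=T/J$ is at most $\rho^3\underline w/\Lambda$. Put $p=\eta\Lambda/\rho^3\le1$. Then $J=\widetilde O(n)$ and $pJ=\widetilde O(d)$.

The state is a vector $\theta^k\in\mathbb R^{n+s}$, with $\theta^0=0$, together with stored vectors $\xi,\sigma,\lambda$. Let $v^k=\sinh\theta^k$, coordinatewise. Each auxiliary coordinate is a block by itself.

To *refresh* an original block $i$ at step $k$, call its oracle at $v_i^k$ and store the answer. To refresh an auxiliary coordinate, copy the corresponding entry of $v^k$ into $\lambda$.

Step $k=0,\dots,J-1$ is as follows.

1. If $k=0$, refresh all blocks. Otherwise refresh each block that satisfies one of the following conditions, where $k'$ is its last refresh time and $j$ ranges over its coordinates.
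   - **(R1)** $(k-k')\,\eta\max_j\cosh\theta_j^{k'}\ge\rho$.
   - **(R2)** $\max_j|\theta_j^k-\theta_j^{k-2^r}|\ge1/\ell$ for some $r\ge0$ with $2^r\mid k$.

   The stored vectors now define $\xi^k,\sigma^k,\lambda^k,\hat v^k,e_k,f_k,g_k,F_k$.
2. Draw a uniform row $h_k$. With probability $p$ put $a_k=(\eta/p)\langle h_k,(g_k,f_k)\rangle$; we call this a *jump*. Otherwise put $a_k=0$. If $\sum_{k'\le k}a_{k'}^2>\rho^2$, *abort*.
3. Put $\theta^{k+1}=\theta^k+\eta(e_k,0)-a_k\mathcal Th_k$.

If no step aborts, return the averages of $\xi^k$ and $\sigma^k$. After an abort, start again, making at most $\ell$ attempts.

### 3.4 Correctness

Let $\mathbb E_k$ denote expectation given the steps before $k$. By (4),
$$\theta^{k+1}-\theta^k=-\eta F_k-\zeta_k,\qquad \zeta_k=a_k\mathcal Th_k-\mathbb E_k[a_k\mathcal Th_k].$$
Every time interval is a union of at most $2\log_2J\le\ell$ dyadic intervals. So if step $k$ uses a refresh of coordinate $j$ made at step $k'$, rule (R2) ensures that
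$$|\theta_j^k-\theta_j^{k'}|\le1.\tag{6}$$

Define
$$\Phi_k=\sum_{j\le n+s}w_j\cosh\theta_j^k,\qquad D_k=\eta\sum_{k'<k}\|F_{k'}\|^2,\qquad Q_k=\langle\xi^k-\xi^*,\sigma^k-\sigma^*\rangle.$$
Call step $k$ *regular* if no earlier step aborted and $\Phi_{k'}+D_{k'}\le\Lambda$ for all $k'\le k$. Regularity is determined by the steps before $k$. Step 0 is regular.

**Bounds at a regular step.** By (6), $\|\hat v^k\|_{w,1}\lesssim\Phi_k$. Hence $\|\hat v^k-v^*\|\lesssim\Lambda/\sqrt{\underline w}$. Since $Q_k\le O(d)$, inequality (3) gives $\|F_k\|\lesssim\Lambda/\sqrt{\underline w}$. Therefore
$$\eta\|F_k\|_\infty\lesssim\rho^3,\qquad D_{k+1}\le\Lambda+O(\rho^3\Lambda)\le2\Lambda.\tag{7}$$
By (4), $\mathbb E_ka_k^2\lesssim(\rho^3/\Lambda)\,\eta\|F_k\|^2$. The sum of $\mathbb E_ka_k^2$ over all regular steps is thus always $O(\rho^3)$. By Markov's inequality, the probability of aborting at a regular step is $O(\rho)$.

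**The noise.** Put $q_k=a_k^2+\mathbb E_ka_k^2+\rho^2/J$ and $q(I)=\sum_{k\in I}q_k$. Call a nonempty interval $I$ *good* if all its steps are regular and none aborts. For a good interval, $\rho^2/J\le q(I)\le3\rho^2$. By (5),
$$\|\zeta_k\|_\infty^2+\mathbb E_k\|\zeta_k\|_\infty^2\lesssim\ell q_k.\tag{8}$$

Let $X_k$ be martingale differences with $|X_k|\le\|\zeta_k\|_\infty$, set to zero at nonregular steps. We use the self-normalized bound of [BT]. The elementary inequality $\exp(x-x^2/2)\le1+x+x^2/2$ gives, for fixed $\mu\in\mathbb R$ and fixed $I$,
$$\mathbb E\exp\Big(\mu\sum_{k\in I}X_k-\frac{\mu^2}2\sum_{k\in I}\big(X_k^2+\mathbb E_kX_k^2\big)\Big)\le1.$$
With probability at least $1-\exp(-\ell)$, the exponent is at most $\ell$. Take a union bound over all $I$ and over $O(\log J)$ signed powers of two $\mu$, and then choose $|\mu|\asymp q(I)^{-1/2}$. By (8), whp $|\sum_{k\in I}X_k|\lesssim\ell\sqrt{q(I)}$ for every good $I$.

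Apply this to each coordinate of $\zeta_k$ and to $\langle v^k-v^*,\zeta_k\rangle/(2\Lambda)$. Whp, for every good $I$,
$$\Big\|\sum_{k\in I}\zeta_k\Big\|_\infty\lesssim\ell\sqrt{q(I)},\qquad \Big|\sum_{k\in I}\langle v^k-v^*,\zeta_k\rangle\Big|\lesssim\ell\rho\Lambda\le\Gamma.\tag{9}$$
Assume (9). The next two estimates are deterministic. In both, suppose that $[0,k_1)$ is good.

**The error from delayed refreshes.** Fix a coordinate $j$ and a maximal interval $I\subseteq[0,k_1)$ of steps that use the same refresh of $j$, made at step $k'$. Put $\chi=\cosh\theta_j^{k'}$. By (R1), $\eta(|I|-1)\le\rho/\chi$. For $k\in I$, (6), Cauchy–Schwarz and (9) give
$$|v_j^k-v_j^{k'}|^2\lesssim\chi^2|\theta_j^k-\theta_j^{k'}|^2\lesssim\chi^2\Big(\frac\rho\chi\,\eta\sum_{k''\in I}F_{k'',j}^2+\ell^2q(I)\Big).$$
The left side vanishes at $k=k'$. Summing over $k$ and using (6) again,
$$\eta\sum_{k\in I}|v_j^k-v_j^{k'}|^2\lesssim\rho^2\eta\sum_{k\in I}F_{k,j}^2+\rho\ell^2\sum_{k\in I}q_k\cosh\theta_j^k.$$
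Also $|\hat v_j^k-v_j^{k'}|\le1$. Multiply by $w_j$ and sum over $I$ and $j$ to obtain
$$\eta\sum_{k<k_1}\|v^k-\hat v^k\|^2\lesssim\rho^2\Lambda+\rho^3\ell^2\Lambda+dT\lesssim\Gamma.\tag{10}$$

**The potential.** Let $V_k=\Phi_k-\langle v^*,\theta^k\rangle$. By (7) and (8), $\|\theta^{k+1}-\theta^k\|_\infty\le1/2$ for $k<k_1$. Taylor's theorem gives
$$V_{k+1}-V_k\le-\eta\langle F_k,\hat v^k-v^*\rangle-\eta\langle F_k,v^k-\hat v^k\rangle-\langle v^k-v^*,\zeta_k\rangle+\Lambda\|\theta^{k+1}-\theta^k\|_\infty^2.$$
Sum over $k<k_1$. The four terms on the right contribute as follows.

- The first is at most $-c_0D_{k_1}+\eta\sum_kQ_k$, by (3).
- The second is at most $\frac{c_0}2D_{k_1}+O(\Gamma)$, by (10).
- The third is $O(\Gamma)$, by (9).
- The fourth is $O(\Lambda\eta D_{k_1}/\underline w+\Lambda\ell\rho^2)=O(\Gamma)$, by (7) and (8).

Moreover $V_0=O(d)$ and $\|\theta^{k_1}\|_\infty\le\ln(2\Lambda/\underline w)+1\le\ell$. Thus $|\langle v^*,\theta^{k_1}\rangle|\lesssim\ell\Gamma$, and
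$$\Phi_{k_1}+\frac{c_0}2D_{k_1}\le\eta\sum_{k<k_1}Q_k+O(\ell\Gamma).\tag{11}$$

Since $Q_k\le O(d)$, this gives $\Phi_{k_1}+D_{k_1}=O(\ell\Gamma)<\Lambda$. By induction, every executed step is regular whenever (9) holds. An attempt therefore aborts with probability $O(\rho)$, and whp some attempt finishes.

**Conclusion.** Consider an attempt that finishes. Inequality (11) with $k_1=J$ gives $\operatorname{avg}_kQ_k\ge-O(\ell\Gamma/T)$, which proves (a). The bound $\|\hat v^k\|_{w,1}\lesssim\Phi_k\lesssim\ell\Gamma$ proves (c).

For (b), let bars denote averages. We have $T\bar F=-\theta^J-\sum_k\zeta_k$, so $\|\bar F\|_\infty\lesssim\ell/T=\epsilon/\ell$. The identity $\bar\sigma+\bar g=M(\bar\lambda+\bar f)$ gives the second claim. For the first, note that
$$B\bar\xi-\beta=B\bar g-w_SU_S^\top(M^*\bar g-\bar f).$$
By (2), for every $y\in\mathbb R^d$,
$$y^\top(B\bar\xi-\beta)\le\|\bar F\|_\infty\big(\|Uy\|_{w,1}+\|U_Sy\|_{w,1}\big)\le\epsilon\|B^\top y\|_1.$$
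The right side is the support function of $\epsilon B[-1,1]^n$. This proves (b).

### 3.5 Running time

**Preprocessing.** Draw the jump times and their rows in advance. Whp there are $\widetilde O(d)$ jumps. The fast Walsh–Hadamard transform gives $Bh'$ for all rows in time $\widetilde O(nd)$.

Next compute $H_S^{-1}$ and $Y$, and compute $Yh''$, $H_S^{-1}Bh'$ and $M^*h'$ for all jump rows together. Every matrix involved has $\widetilde O(d)$ rows and columns, so this costs $\widetilde O(\mathrm{MM}(d))$.

**Steps.** Maintain $Y\lambda$ and $B\xi-\beta$, at cost $O(d)$ per refresh. At a jump, evaluate
$$\langle h,(g,f)\rangle=(H_S^{-1}Bh'+Yh'')^\top(B\xi-\beta)+(Bh')^\top Y\lambda-\langle h',\sigma\rangle$$
in time $\widetilde O(n)$. All jumps together cost $\widetilde O(nd)$.

Store the last $s$ coordinates of every $\theta^k$ explicitly. The first $n$ coordinates equal $\Sigma^k+Uy^k$, where
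$$\Sigma^k=\eta\sum_{k'<k}\sigma^{k'},\qquad y^0=0,\qquad y^{k+1}=y^k-\eta Y\lambda^k-a_kYh_k''.$$
Store every $y^k$. This costs $\widetilde O(d)$ per step.

Each entry of $\Sigma^k$ is piecewise linear in $k$, with breakpoints only at its refreshes. By storing the breakpoints, we can evaluate any coordinate of $\theta$, at the present or any past step, in time $\widetilde O(d)$. Hence a refresh costs $\widetilde O(d)$. The returned averages are obtained from the refresh history.

**Rule (R1).** These refreshes are scheduled in a priority queue. By (6), each one is preceded by an interval on which $\eta\sum_k\max_j\cosh\theta_j^k\gtrsim\rho$ for its block. Since $\sum_j\cosh\theta_j^k\le\Lambda/\underline w$, there are $O(T\Lambda/(\rho\underline w))=\widetilde O(n)$ of them.

**Rule (R2).** Auxiliary coordinates are checked directly. For the others, draw a matrix from (S2) and matrices $\Pi_\mu$ from (S3) for all powers of two $\mu\le n$.

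For each of these matrices $\Pi$, precompute $\Pi U$ in time $\widetilde O(nd)$. Store the breakpoints of the entries of $\Pi\Sigma^k$ as above; a refresh adds $\widetilde O(1)$ of them. Any entry of $\Pi(\Sigma^k+Uy^k)$ is then available in time $\widetilde O(d)$.

Let $\Delta_I$ be the change of the first $n$ coordinates of $\theta$ over a dyadic interval $I$ that has just ended. Use (S2) to get $X$ with $\|\Delta_I\|_2\le X\le4\|\Delta_I\|_2$. Apply (S3) with the least power of two $\mu\ge1+\ell^2X^2$, and test each listed coordinate exactly. If $\mu>n$, test all coordinates instead; if $X=0$, test none. Including the resulting refreshes, this costs $\widetilde O(d(1+\|\Delta_I\|_2^2))$.

The process of Section 3.3 is defined without reference to these sketches. The implementation follows that process exactly until a sketch first fails. A union bound over its $O(J)$ dyadic intervals therefore shows that whp no sketch fails.

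Finally, sum over the dyadic intervals of one length. Cauchy–Schwarz, (7) and (9) give
$$\sum_I\|\Delta_I\|_2^2\lesssim\frac{T\Lambda+d\ell^2\rho^2}{\underline w}=\widetilde O(n).$$
There are $O(\log J)$ lengths, so (R2) costs $\widetilde O(nd)$ in total. This proves Proposition 4. ∎

### 3.6 Exact feasibility

**Corollary 5.** Assume (1). Given $\beta\in B[-1,1]^n$, whp one finds $\xi$ with $B\xi=\beta$ and $\|\xi\|_\infty\le2$ in time $\widetilde O(nd+\mathrm{MM}(d))$.

*Proof.* Use the oracle that returns $\xi_j=\max(-1,\min(1,z_j))$ and $\sigma_j=\xi_j-z_j$. Choose $\xi^*\in[-1,1]^n$ with $B\xi^*=\beta$. Then $(\xi_j-\xi_j^*)\sigma_j\le0$, so $(\xi^*,0)$ is a reference pair.

Proposition 4 gives $\bar\xi\in[-1,1]^n$ with $(\beta-B\bar\xi)/\epsilon\in B[-1,1]^n$. Repeat on this rescaled remainder. After $\ell$ rounds we have $\xi$ with $\|\xi\|_\infty\le1/(1-\epsilon)$ and $\beta'=\beta-B\xi\in\epsilon^\ell B[-1,1]^n$.

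Take a sample satisfying (2), and for each $r\le s$ add $(w_S/w_{j_r})\,u_{j_r}^\top H_S^{-1}\beta'$ to $\xi_{j_r}$. This adds exactly $\beta'$ to $B\xi$. Since $\beta'^\top H^{-1}\beta'\lesssim d\epsilon^{2\ell}$, each coordinate changes by at most $(n\ell)^{O(1)}\epsilon^\ell\le1/2$. ∎

## 4. Matrix Lewis weights

We use a matrix-valued version of the $\ell_1$ Lewis weight iteration of Cohen and Peng [CP]. Its key property is monotonicity in the metric.

Let $A\in\mathbb R^{d\times n}$ have rank $d$ and column blocks $A_i$ of width $O(1)$. Let $G=(G_i)$ be block diagonal and positive definite. Put $\kappa=d/n$ and $C_i=A_iG_i^{-1/2}$. For $X\succ0$ define
$$\mathcal W_i(X)=(C_i^\top X^{-1}C_i+\kappa^2I)^{1/2},\qquad \mathcal F_G(X)=\sum_iC_i\mathcal W_i(X)^{-1}C_i^\top .$$

The square root is operator monotone. So for $a\ge1$, $X\preceq aX'$ implies $\mathcal F_G(X)\preceq\sqrt a\,\mathcal F_G(X')$. Thus $\mathcal F_G$ is monotone, and it is a $\frac12$-contraction for the complete Thompson metric
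$$\operatorname{dist}(X,X')=\min\{\ln a:\ a^{-1}X'\preceq X\preceq aX'\}.$$
Let $X_G$ be its unique fixed point. Define a norm on block $i$ by
$$N_i^G(y)^2=y^\top A_i^\top X_G^{-1}A_iy+\kappa^2\,y^\top G_iy.$$

**Lemma 6.**

(a) If $G'\preceq aG$, then $N_i^{G'}\le\sqrt a\,N_i^G$ for all $i$.

(b) Whp, in time $\widetilde O(nd+\mathrm{MM}(d))$, one computes weights $w_j\lesssim1$ and a block diagonal $E=(E_i)$ with $E_i^\top G_iE_i=I$, such that $U=W^{-1}E^\top A^\top$ satisfies (1) and
$$N_i^G(E_i\xi_i)\asymp\sum_{j\in\text{block }i}w_j|\xi_j|\qquad\text{for all }i\text{ and }\xi_i.$$

*Proof.* (a) Replacing $G$ by $aG$ divides $X_G$ by $a$ and multiplies $N_i^G$ by $\sqrt a$. So we may assume $a=1$, in which case $C_i'C_i'^\top\succeq C_iC_i^\top$. A singular value decomposition gives
$$C_i\mathcal W_i(X)^{-1}C_i^\top=X^{1/2}\,\Theta\big(X^{-1/2}C_iC_i^\top X^{-1/2}\big)\,X^{1/2},$$
where $\Theta(x)=\sqrt{x+\kappa^2}-\kappa^2/\sqrt{x+\kappa^2}$. This function is operator monotone, so $\mathcal F_{G'}(X_G)\succeq\mathcal F_G(X_G)=X_G$. Iterating $\mathcal F_{G'}$ gives $X_{G'}\succeq X_G$, and (a) follows.

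(b) Let $W_i^*=\mathcal W_i(X_G)\succeq\kappa I$. Then
$$W_i^*-\kappa^2(W_i^*)^{-1}=(W_i^*)^{-1/2}C_i^\top X_G^{-1}C_i(W_i^*)^{-1/2}.$$
By the fixed point equation, these matrices are the diagonal blocks of an orthogonal projection of rank $d$. Hence $W_i^*\preceq2I$ and $\sum_i\operatorname{tr}W_i^*\le d+\kappa n=2d$.

Start with $\widetilde W_i=I$ and repeat the following $\ell$ times. For $X=\sum_iC_i\widetilde W_i^{-1}C_i^\top$, compute $L_i\asymp C_i^\top X^{-1}C_i$, and set $\widetilde W_i\leftarrow(L_i+\kappa^2I)^{1/2}$.

To compute the $L_i$, use (S1) to find $Z$ with $\widetilde O(d)$ rows and $Z^\top Z\asymp X$. With $\Omega$ from (S2), let $L_i$ be the Gram matrix of $\Omega Z(Z^\top Z)^{-1}C_i$. One round costs $\widetilde O(nd+\mathrm{MM}(d))$.

Suppose $\operatorname{dist}(\widetilde W,W^*)=\Delta$ before a round. Then $\operatorname{dist}(X,X_G)\le\Delta$. After the round,
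$$\operatorname{dist}(\widetilde W^2,(W^*)^2)\le\Delta+O(1),\qquad \operatorname{dist}(\widetilde W,W^*)\le\Delta/2+O(1).$$
Initially $\Delta\le\ell$, so at the end both distances are $O(1)$.

Diagonalize $\widetilde W_i=O_i\operatorname{diag}(w_j)O_i^\top$ and put $E_i=G_i^{-1/2}O_i$. Then $\kappa\le w_j\lesssim1$, $\sum_jw_j\lesssim d$, and $H=\sum_iC_i\widetilde W_i^{-1}C_i^\top\asymp X_G$. Also
$$N_i^G(E_i\xi_i)^2=\|W_i^*O_i\xi_i\|_2^2\asymp\sum_{j\in\text{block }i}w_j^2\xi_j^2.$$
Blocks have constant size, so this is the claimed equivalence. Taking $\xi_i$ to be a coordinate vector gives $u_j^\top H^{-1}u_j\lesssim1$. ∎

## 5. Proof of Theorem 1

### 5.1 Reformulation

We use the initialization of [LSZ, Lemma D.2] and make the objective a variable. Add a block $x_{m+1}\in K_{m+1}=[0,2]$, with barrier $-\ln x_{m+1}-\ln(2-x_{m+1})$, and a free scalar block $x_0$. Minimize $x_0$ subject to $x\in K$ and
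$$Ax+x_{m+1}(b-Ax^\circ)=b,\qquad x_0=\frac{\delta}{LR}c^\top x+x_{m+1}.$$
Taking $x=x^\circ$ and $x_{m+1}=1$ gives a feasible point that minimizes every barrier. Its optimality gap is at most 2.

A feasible point with gap at most $\delta^2$ satisfies
$$\frac\delta{LR}c^\top x+x_{m+1}\le\frac\delta{LR}\mathrm{OPT}+\delta^2.$$
Hence $c^\top x\le\mathrm{OPT}+LR\delta$ and $x_{m+1}\le3\delta$. Since $Ax-b=x_{m+1}(Ax^\circ-b)$, such a point meets the requirements of Theorem 1.

From now on $A,b,x,n,d$ refer to the new problem. Its matrix has full row rank, and its dimensions have grown by at most 2.

Fix an optimum $x^*$. By Slater's condition there is $s^*\in\operatorname{im}A^\top$ with $s_0^*=-1$ and
$$s_i^{*\top}(y-x_i^*)\ge0\qquad\text{for all }i\ge1\text{ and }y\in K_i.$$
Whenever $Ax=b$,
$$x_0-x_0^*=\sum_{i\ge1}s_i^{*\top}(x_i-x_i^*).\tag{12}$$

### 5.2 The algorithm

Let $\gamma=\ell^{-3}$ and $t_r=(1-\gamma/2)^r$. Let $x^0$ be the feasible point above. Phase $r=0,1,\dots$ starts from $x=x^r$ and $t=t_r$.

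1. Apply Lemma 6 to the metric $G^r$ given by $G_0=t^{-2}$ and $G_i=\nabla^2\phi_i(x_i)$ for $i\ge1$. This gives $E,W,U$, with $E_0=t$ and $B=AE$. Let $W_i$ be the $i$-th block of $W$, and let $\tau_i=\tau_i^r$ be its largest entry.
2. Run Proposition 4 with $\beta=0$ and the following oracles.
   - Block 0 returns $\sigma_0=-1/w_0$ and $\xi_0=z_0+\sigma_0$.
   - Block $i\ge1$ applies Lemma 3 to $\varphi_i(\xi_i)=\phi_i(x_i+E_i\xi_i)$ with $D=W_i/\tau_i$. It returns the resulting $\xi_i$ and $\sigma_i=-\tau_iW_i^{-1}\nabla\varphi_i(\xi_i)$.
3. Use Corollary 5 to find $\xi^{\rm c}$ with $B\xi^{\rm c}=-B\bar\xi$ and $\|\xi^{\rm c}\|_\infty\le2\epsilon$.
4. Put $x^{r+1}=x+\gamma E(\bar\xi+\xi^{\rm c})$.

Write $N_i^r=N_i^{G^r}$. We prove by induction that, as long as the subroutines succeed, $x^r$ is feasible, $x_i^r\in\operatorname{int}K_i$ for $i\ge1$, and
$$x_0^r-x_0^*\le\Gamma t_r,\tag{I1}$$
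$$\sum_{i\ge1}N_i^r(x_i^r-x_i^*)\le\Gamma.\tag{I2}$$

Lemma 6(b) gives $N_i^r(y)\lesssim\tau_i^r\|y\|_{x_i^r}$ for $i\ge1$, and $\sum_i\tau_i^r\lesssim d$. At $r=0$ the barrier gradients vanish, so Lemma 2(a) shows that the sum in (I2) is $O(d)$. Thus both invariants hold initially.

### 5.3 One phase

Assume the invariants up to phase $r$.

**A reference pair.** Put
$$\xi^*=E^{-1}(x^*-x),\qquad \sigma^*=W^{-1}E^\top s^*/t.$$
Then $B\xi^*=0$, $\sigma^*\in\operatorname{im}U$ and $\sigma_0^*=-1/w_0$. The invariants and Lemma 6(b) give $\|\xi^*\|_{w,1}\lesssim\Gamma$.

The Dikin ellipsoid at $x_i$ lies in $K_i$, so $\|E_i^\top s_i^*\|_2\le s_i^{*\top}(x_i-x_i^*)$. By (12) and (I1),
$$\sum_{i\ge1}\|E_i^\top s_i^*\|_2\le\Gamma t.\tag{13}$$
Hence $\|\sigma^*\|_{w,1}\lesssim\Gamma$.

For a response $(\xi,\sigma)$, write $\hat x=x+E\xi$. By Lemma 2(a),
$$\begin{aligned}-\langle\xi-\xi^*,\sigma-\sigma^*\rangle&=\sum_{i\ge1}\big(\tau_i\nabla\phi_i(\hat x_i)+s_i^*/t\big)^\top(\hat x_i-x_i^*)\\&\ge\sum_{i\ge1}\Big(\tau_i\|\hat x_i-x_i^*\|_{\hat x_i}+s_i^{*\top}(\hat x_i-x_i^*)/t\Big)-O(d).\end{aligned}$$
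Both terms in each summand of the last line are nonnegative. So $(\xi^*,\sigma^*)$ is a reference pair, and Proposition 4 applies. Part (b) justifies step 3. Part (a), with $\epsilon\Gamma=d\ell^2$, gives
$$\operatorname{avg}_k\sum_{i\ge1}\Big(\tau_i\|\hat x_i^k-x_i^*\|_{\hat x_i^k}+s_i^{*\top}(\hat x_i^k-x_i^*)/t\Big)\le2\epsilon\Gamma.\tag{14}$$

**Feasibility and (I1).** By construction $Ax^{r+1}=b$. For $i\ge1$,
$$x_i^{r+1}=(1-2\gamma)x_i+\gamma\operatorname{avg}_k\hat x_i^k+\gamma(x_i+E_i\xi_i^{\rm c}).\tag{15}$$
Since $\|\xi_i^{\rm c}\|_2\le1$, this point lies in $\operatorname{int}K_i$. By (12), (13) and (14),
$$x_0^{r+1}-x_0^*\le(1-\gamma+O(\gamma\epsilon))\,\Gamma t\le\Gamma t_{r+1}.$$

**Distance to the optimum, with the old weights.** Apply Lemma 2(c) to (15) and use (14):
$$\sum_{i\ge1}\tau_i^r\,\|x_i^{r+1}-x_i^*\|_{x_i^{r+1}}\lesssim\frac{d+\epsilon\Gamma}{\gamma}\lesssim\frac\Gamma{\ell^2}.\tag{16}$$

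**Length of the step.** The closed unit ball lies in the closure of the domain of $\varphi_i$. Therefore $\|\nabla\varphi_i(\xi_i)\|_2\le\nu+\nabla\varphi_i(\xi_i)^\top\xi_i$. Also $\sum_{i\ge1}s_i^{*\top}(\hat x_i-x_i)\ge-\Gamma t$, by (12) and (I1). Every response thus satisfies
$$\sum_{i\ge1}\tau_i\|\nabla\varphi_i(\xi_i)\|_2\le O(d)+\Gamma-\langle\xi,\sigma-\sigma^*\rangle.$$
Since $B\xi^*=0$, the vector $\xi^*$ is orthogonal to $\operatorname{im}U$. Proposition 4(a) and (b) then give
$$-\operatorname{avg}_k\langle\xi^k,\sigma^k-\sigma^*\rangle\le\epsilon\Gamma-\langle\xi^*,\bar\sigma-\sigma^*\rangle\le\epsilon\Gamma+\epsilon\|\xi^*\|_{w,1}.$$
Together these two inequalities give $\|\bar\sigma\|_{w,1}\lesssim\Gamma$. By Proposition 4(c), $\|\bar\xi\|_{w,1}\lesssim\ell\Gamma$. Hence
$$\sum_{i\ge1}N_i^r(x_i^{r+1}-x_i^r)\lesssim\gamma\|\bar\xi+\xi^{\rm c}\|_{w,1}\lesssim\frac\Gamma{\ell^2}.\tag{17}$$

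### 5.4 Restoring (I2)

Inequality (16) uses the old weights, and a weight may grow a lot in one phase. However, it cannot double in $\ell$ consecutive phases, because $d/n\le\tau_i\lesssim1$. We use this to choose an index $r_i$ for each block $i\ge1$.

- If $r<\ell$, put $r_i=0$.
- If $r\ge\ell$, choose $r_i\in(r-\ell,r]$ with $\tau_i^{r_i}\le2\tau_i^{r_i-1}$.

Let $r_i\le r'\le r$. By (15), in every block other than block 0, the point $x^{r+1}$ is a convex combination of points of the block's set that gives weight at least $(1-2\gamma)^\ell\ge1/2$ to $x^{r'}$. Also $t_{r+1}\ge t_{r'}/2$. Lemma 2(b) gives $G^{r+1}\lesssim G^{r'}$, and Lemma 6(a) gives $N_i^{r+1}\lesssim N_i^{r'}$. By the triangle inequality,
$$N_i^{r+1}(x_i^{r+1}-x_i^*)\lesssim N_i^{r_i}(x_i^{r_i}-x_i^*)+\sum_{r'=r_i}^rN_i^{r'}(x_i^{r'+1}-x_i^{r'}).$$

Sum over $i\ge1$. At most $\ell$ phases occur, so by (17) the second terms contribute $O(\Gamma/\ell)$.

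If $r<\ell$, the first terms contribute $O(d)$, as in the base case. If $r\ge\ell$, then
$$N_i^{r_i}(x_i^{r_i}-x_i^*)\lesssim\tau_i^{r_i-1}\|x_i^{r_i}-x_i^*\|_{x_i^{r_i}}.$$
Group the blocks by the value of $r_i$ and apply (16) to each of the at most $\ell$ groups. The contribution is again $O(\Gamma/\ell)$.

The total is $O(d+\Gamma/\ell)\le\Gamma$. This proves (I2) and completes the induction.

### 5.5 Total cost

By (I1), the gap is at most $\delta^2$ after $O(\ell^3\log(\Gamma/\delta))=\widetilde O(\log(1/\delta))$ phases. Each phase takes time $\widetilde O(nd+\mathrm{MM}(d))$. We halt if this time budget is exceeded.

Each subroutine uses fresh randomness and succeeds whp, given that the earlier ones succeeded. The total failure probability is at most $(n\ell)^{O(1)}\log(1/\delta)\exp(-\ell)$, which is at most $n^{-10}$ for large enough $C_0$. This proves Theorem 1. ∎
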